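\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{conja}[thma]{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{set}[thm]{Setup}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\ms}{\mathscr}
\newcommand{\eps}{\varepsilon}
\newcommand{\bfe}{\mathbf e}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sec}{Sec}
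\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}

\title{Almost All Plane Curves and Hyperelliptic Curves over Function Fields Have No Unexpected Points of Degree Less Than the Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the plane curves of a fixed degree $n\ge4$, or the hyperelliptic curves of a fixed genus $g\ge2$, over a global function field with constant field $\F_q$. We prove that, for all but finitely many $q$, $100\%$ of these curves have no unexpected closed point of any degree less than the genus. It follows that $100\%$ of them have no isolated points, apart from the marked point when there is one. The characteristic and the base curve are arbitrary. The proof combines a linear height bound on the theta divisor with a lower bound, valid in every characteristic, for the codimension of the locus of curves carrying a divisor class of small height.
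\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

A random curve of genus $g\ge2$ over a global field should have no rational points other than those built into its equation. Conjectures of this kind were made by Poonen and Voloch \cite[Conjecture 2.2]{PV} and by Granville \cite[Conjecture 1.3]{Gra}, among others. The same question for points of higher degree was taken up by Gunther and Morrow \cite{GM} and by Laga and Swaminathan \cite{LS}.

Some points of higher degree are always present: a plane curve can be intersected with other plane curves, and on a hyperelliptic curve one can pull back points of $\PP^1$. Call a closed point \emph{expected} if it is linearly equivalent to a multiple of the divisor at infinity, and \emph{unexpected} otherwise. The $k$th symmetric power of a curve is of general type exactly when $k<g$, so the natural form of the prediction is the following.

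\begin{conja}\label{conj:main}
Let $K$ be a global field. Order by height the plane curves of a fixed degree $n\ge4$, or the hyperelliptic curves of a fixed genus $g\ge2$, over $K$. Then $100\%$ of them have no unexpected closed point of degree less than the genus.
\end{conja}

We prove Conjecture~\ref{conj:main} over every global function field whose constant field is large enough in terms of $n$ or $g$. The field stays fixed as the height grows.

\begin{set}\label{set:main}
Let $B$ be a smooth, projective, geometrically connected curve of genus $g_B$ over $\F_q$, let $p$ be the characteristic, and let $K=\F_q(B)$. Fix one of the following families of curves of genus $g$. Each has weighted coefficients and a divisor at infinity $H$.
\begin{itemize}
\item[$(\mathrm P_n)$] The plane curves $\sum_{i+j\le n}a_{ij}x^iy^j=0$, where $n\ge4$. Every coefficient has weight $1$, and $H$ is cut out by the line at infinity.
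\item[$(\mathrm E_g)$] The double covers of $\PP^1$ given by $y^2+(\sum_{i\le g+1}b_ix^i)y=\sum_{i\le 2g+2}c_ix^i$, where $g\ge2$. The $b_i$ have weight $1$, the $c_i$ have weight $2$, and $H$ is the fiber over $x=\infty$.
\item[$(\mathrm O_g)$] The double covers of $\PP^1$ given by $y^2+(\sum_{i\le g}b_ix^i)y=x^{2g+1}+\sum_{i\le 2g}c_ix^i$, where $g\ge2$. Here $b_i$ has weight $2g+1-2i$, $c_i$ has weight $4g+2-2i$, and $H$ is the point at infinity $P_\infty$.
\end{itemize}
Write $f=(f_1,\dots,f_M)$ for the tuple of coefficients, $w_1,\dots,w_M$ for their weights, and $C_f$ for the projective curve. For a line bundle $\ms L$ of degree $d$ on $B$, set
\[V(\ms L):=\bigoplus_{i=1}^MH^0(B,\ms L^{w_i}).\]
A property holds for \emph{almost all} $f$ if the proportion of $f\in V(\ms L)$ having it tends to $1$ as $d\to\infty$.
\end{set}

When $K=\F_q(t)$, this means that $f_i$ is a random polynomial of degree at most $w_id$. When $p\ne2$, completing the square turns the last two families into the uniformly distributed families $y^2=c(x)$.

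\begin{thma}[= Theorem~\ref{thm:main}]\label{thma:main}
There is a constant $q_0$, depending only on the family, with the following property. If $q\ge q_0$, then for almost all $f$, every effective divisor of degree less than $g$ on $C_f$ is linearly equivalent to a multiple of $H$.
\end{thma}

\begin{cora}\label{cora:explicit}
Suppose $q\ge q_0$. For almost all $f$, the following hold.
\begin{enumerate}
\item In the family $(\mathrm P_n)$, every closed point of degree less than $g$ is the complete intersection of $C_f$ with another plane curve. In particular, if $n\ge5$, the least degree of a closed point of $C_f$ is exactly $n$.
\item In the families $(\mathrm E_g)$ and $(\mathrm O_g)$, every closed point of degree less than $g$, other than $P_\infty$, is the pullback of a closed point of $\PP^1_K$.
\end{enumerate}
\end{cora}

Let $W_k\subset\Pic^k_C$ be the locus of effective classes. Following \cite{BELOV,VV}, a closed point $x$ of degree $k$ on a curve $C$ is \emph{isolated} if $h^0(C,\ms O(x))=1$ and there is no abelian subvariety $A'$ of the Jacobian with positive rank and $[x]+A'\subset W_k$.

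\begin{cora}\label{cora:isolated}
Suppose $q\ge q_0$. Almost all curves in the families $(\mathrm P_n)$ and $(\mathrm E_g)$ have no isolated point of any degree. Almost all curves in the family $(\mathrm O_g)$ have no isolated point other than $P_\infty$.
\end{cora}

\begin{rem}
One does not expect Theorem~\ref{thma:main} to extend to degree $g$. In the family $(\mathrm O_g)$, a nonzero $K$-point of the Jacobian is the class of $D-kP_\infty$, where $D$ is effective of degree $1\le k\le g$ and contains neither $P_\infty$ nor a pullback from $\PP^1$. When the conclusion of the theorem holds, $D$ must be a single unexpected point of degree $g$. A positive proportion of these Jacobians are believed to have positive rank.
\end{rem}

The proof also gives a statement about all divisor classes of small height. The height $h$ below is the logarithmic Weil height for the embedding fixed in Construction~\ref{con:Y}.

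\begin{thma}[= Theorem~\ref{thm:small}]\label{thma:small}
For every $\kappa>0$, there is a constant $q_0(\kappa)$, depending only on $\kappa$ and the family, with the following property. If $q\ge q_0(\kappa)$, then for almost all $f$, every $P\in\Pic^k_{C_f}(K)$ with $0\le k\le g$ and $h(P)\le\kappa d$ is a multiple of $H$.
\end{thma}

\begin{rem}
The constant $q_0$ in Theorem~\ref{thma:main} depends on neither $p$ nor $B$, but our argument does not compute it. We do not prove Conjecture~\ref{conj:main} for the finitely many $q<q_0$, or for number fields.
\end{rem}

\subsubsection*{\bf Prior Work}
Over $\Q$, Poonen and Stoll \cite{PS} showed that for $g\ge3$ a positive proportion of odd degree hyperelliptic curves have only one rational point, and that the proportion tends to $1$ as $g\to\infty$. Bhargava \cite{Bha} proved an analogue in even degree, and Bhargava, Gross, and Wang \cite{BGW} treated points of odd degree. Bhargava, Shankar, and Wang \cite{BSW} have extended results of \cite{Bha,BGW} to global fields of characteristic different from $2$. For quadratic points, Laga and Swaminathan \cite{LS} obtained a positive proportion of odd degree curves with no unexpected ones when $g\ge4$, improving on conditional work in \cite{GM}.

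These results rest on averages of $2$-Selmer groups, and none gives density $1$ in a fixed genus. Laga and Thorne \cite{LT} do obtain density $1$, for the absence of nonzero points on odd hyperelliptic Jacobians over $\Q$ below an explicit multiple of the logarithmic height of the curve. Theorem~\ref{thma:small} is a function field counterpart in which the multiple can be made as large as one likes by taking $q$ large. We know of no published result giving Conjecture~\ref{conj:main} in all degrees below the genus, for any $g\ge3$ and any global field.

\subsubsection*{\bf Ideas of the Proof}
There are three steps.
\begin{enumerate}
\item For almost all $f$, the $K$-points of $W_k$ with $k<g$ have height $O(d)$, with a constant independent of $K$.

For $k=1$, bounds of this kind go back to Szpiro \cite{Szp}. In general we use Manin maps, in the jet space form of Buium \cite{Bui} and Buium--Voloch \cite{BV}. We bound their heights by dividing the point by a large integer, a device reminiscent of \cite{McQ}. We then use higher Gauss maps. This last idea is due to Pillay and Ziegler \cite{PZ}, who used it to reprove cases of Hrushovski's theorem \cite{Hru}; see also \cite{AV}.

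\item An unexpected class of height $O(d)$ deforms only along a locus whose codimension is at least a fixed multiple of $d$.

This is a statement in the spirit of the explicit Noether--Lefschetz theorem \cite{Gre}. In characteristic $p$ a tangent space computation does not suffice, since the first order obstruction vanishes on multiples of $p$. We use obstructions of higher order instead. If the locus has small codimension, the class extends to a thick neighborhood of $B$ in a ruled surface. An argument of Borel--Dwork type (compare \cite{HM,Bos}) then extends it to an entire pencil of curves, where the Picard group is easy to compute.

\item By B\'ezout's theorem, these loci have total degree at most exponential in $d$. For large $q$, the saving from the codimension outweighs the degree.
\end{enumerate}

\subsubsection*{\bf Paper Organization}
Section~\ref{sect:conv} fixes notation. In Section~\ref{sect:pic} we construct a projective model of the Picard scheme and prove two of its properties for almost all $f$. Section~\ref{sect:height} carries out step (1), and Section~\ref{sect:count} carries out steps (2) and (3). These two sections are independent of each other. The main results are deduced in Section~\ref{sect:main}. The sieve estimates we need are proved in Appendix~\ref{app:sieve}.

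\section{\bf Conventions}\label{sect:conv}

\subsubsection*{\bf Heights} Degrees of places are taken over $\F_q$. For a finite extension $K'/K$ and $x\in\PP^r(K')$, we put
\[h(x):=\frac1{[K':K]}\sum_w\max_i(-w(x_i))\deg w.\]
The height of an affine tuple $(x_1,\dots,x_r)$ is $h(1:x_1:\dots:x_r)$.

\subsubsection*{\bf Derivatives} Let $t\in K$ be a separating element. There is a unique $\F_q$-algebra map $\tau\colon K^{\rm sep}\to K^{\rm sep}[[\eps]]$ which is the identity modulo $\eps$ and sends $t$ to $t+\eps$. We write $\tau(x)=\sum_j\partial_j(x)\eps^j$. The Hasse derivatives $\partial_j$ are iterative: applying $\tau$ in the variable $\eps_1$ and then in $\eps_2$ amounts to applying it in $\eps_1+\eps_2$.

\subsubsection*{\bf Trivializations} Given $K$, fix a place $v_0$ and a separating element $t$ with no pole outside $v_0$. Fix effective representatives $D_1,\dots,D_l$ for the finite group $\Pic(B)/\langle v_0\rangle$. Let $S$ be a finite set of places containing $v_0$, the supports of the $D_i$, and the zeros of $dt$. We write each $\ms L$ of large degree as $\ms O_B(D_i+mv_0)$ with $m\ge0$. Then $f\in V(\ms L)$ is a tuple of $S$-integers in $K$, and $h(f)\le d\max_iw_i$.

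\subsubsection*{\bf Weights} Let $\A=\A^M_\Z$ be the space of coefficients, with $\G_m$ acting through the weights. We take $f_1$ to be the constant coefficient, $a_{00}$ or $c_0$, and put $\bfe=(1,0,\dots,0)$. If $Y$ is a scheme with a $\G_m$-action, then $Y_{\ms L}\to B$ denotes its twist by $\ms L$, normalized so that functions of weight $w$ take values in $\ms L^w$. Thus $V(\ms L)$ is the space of sections of $\A_{\ms L}$.

\section{\bf The Picard Scheme of a Random Curve}\label{sect:pic}

\subsection{Background on the Universal Families}
We use the following known facts.

\begin{prop}\label{prop:generic}
Let $\Bbbk$ be an algebraically closed field, and let $A$ be the Jacobian of the generic member of the family over $\Bbbk(f_1,\dots,f_M)$. Then $A$ is geometrically simple, and is not geometrically isogenous to an abelian variety defined over $\Bbbk$. If $\Bbbk$ has positive characteristic, then $A$ is ordinary.
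\end{prop}
\begin{proof}
The $\ell$-adic monodromy group is Zariski dense in $\mathrm{Sp}_{2g}$, by \cite[\S\S10.1, 10.2]{KS} for hyperelliptic curves and by \cite[\S11.4]{KS} for plane curves. This implies the first two claims. Ordinarity is proved in \cite{Ill2} for plane curves and in \cite{GP} for hyperelliptic curves in odd characteristic. In characteristic $2$ the generic double cover has $g+1$ branch points, so it is ordinary by the Deuring--Shafarevich formula.
\end{proof}

Let $U\subset\A$ be the open set over which $C_f$ is a geometrically integral curve, and let $U_0\subset U$ be the open set over which it is smooth. The $\G_m$-action lifts to the universal curve: $(x,y)$ has weights $(0,0)$, $(0,1)$, and $(2,2g+1)$ in the three families.

\begin{construct}\label{con:Y}
Let $\ms P\to U$ be the union of the components of degrees $0,\dots,g$ of the relative Picard scheme. It is smooth and quasi-projective \cite[\S9.3, Theorem 1]{BLR}. Sumihiro's equivariant embedding theorem \cite{Sum} gives a $\G_m$-equivariant immersion $\ms P\hookrightarrow\PP^r\times\A$ over $\A$. We may assume that the coordinates $x_0,\dots,x_r$ have weights $u_0,\dots,u_r$ lying in an interval $[0,u]$.

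Let $Y$ be the closure of $\ms P$. Then $\ms P$ is open in $Y$, and the two agree over $U_0$, where $\ms P$ is proper. Fix finitely many equations for $Y$ which are homogeneous in the $x_i$ and homogeneous for the weights, and let $c\ge2$ bound their total degrees. All of this is defined over $\Z$, so $r$, $u$, and $c$ depend only on the family.
\end{construct}

For $f\in U_0(K)$ and $P\in\ms P_f(K)$, we let $h(P)$ be the height of $P$ in $\PP^r(K)$. If $f\in V(\ms L)$, then $P$ extends uniquely to a section $P\colon B\to Y_{\ms L}$ lying over $f$. This section is given by a line bundle $\ms H$ and sections $x_i\in H^0(B,\ms H\otimes\ms L^{u_i})$ with no common zero. Since $\ms L$ is represented by an effective divisor,
\begin{equation}\label{eq:degH}
-ud\le\deg\ms H\le h(P).
\end{equation}

\begin{lemma}\label{lem:codim}
Over $\F_p$, the complement of $U$ has codimension at least $2$ in $\A$. The same holds for the closure $\Sigma\subset\A\times\A$ of the set of pairs $(a,a')$ such that either $a\notin U$, or the derivative of the equation in the direction $a'$ vanishes at a singular point of $C_a$.
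\end{lemma}
\begin{proof}
Reducible plane curves have codimension $n-1$. A non-integral member of $(\mathrm E_g)$ has the form $(y-\alpha)(y-\alpha')=0$ with $\deg\alpha,\deg\alpha'\le g+1$, and these have codimension $g+1$. Every member of $(\mathrm O_g)$ is integral.

If $a\in U\setminus U_0$, then $C_a$ has finitely many singular points. Each imposes a nontrivial linear condition on $a'$; for $(\mathrm O_g)$, note that $P_\infty$ is always a smooth point. Since $U_0$ is dense, the second claim follows.
\end{proof}

\subsection{Two Properties of Almost All Curves}
For $P$ as above, let $\ms N_P$ be the dual of $P^*\Omega_{Y_{\ms L}/\A_{\ms L}}$. It is a vector bundle of rank $g$ on $B$.

\begin{prop}\label{prop:negative}
For almost all $f$, the curve $C_f$ is smooth and, for every $P\in\ms P_f(K)$, all nonzero subsheaves of $\ms N_P$ have slope at most $-d/2$.
\end{prop}
\begin{proof}
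We work over $\F_p$. Choose a nonzero, squarefree, weighted homogeneous polynomial $\Delta$ vanishing on $\A\setminus U_0$. By Lemma~\ref{lem:avoid}(a), $\Delta(f)\ne0$ for almost all $f$.

The dualizing sheaf of the universal curve has the following basis of global sections: $x^iy^j\,dx/\Phi_y$ with $i+j\le n-3$ for the plane curve $\Phi=0$, and $x^i\,dx/(2y+b(x))$ with $i<g$ for the double covers. These sections have weight $-1$ in the first two families and weight $2i+1-2g$ in the third. By duality they give a basis $\omega_1,\dots,\omega_g$ of $\Omega_{\ms P/U}$, of weights $-\lambda_1,\dots,-\lambda_g\le-1$. For some $m$, all the $\Delta^m\omega_i$ extend from the locus $\Delta\ne0$ to sections of $\Omega_{Y/\A}$.

Call a place $v$ \emph{bad} if $v\in S$ or if $(f,\partial_1f)$ reduces into $\Sigma$ modulo $v$. If $v$ is not bad, then the model of $C_f$ over $\ms O_v$ is regular by the Jacobian criterion, and its special fiber is geometrically integral. Over the strict henselization this model has a section, so $P$ is represented by a line bundle. By regularity the line bundle extends to the model. Hence the section $P$ lies in $\ms P_{\ms L}$ at $v$, and the $\omega_i$ are regular there.

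Put $E=\sum_{v\text{ bad}}v(\Delta(f))\,v$, where $\Delta(f)$ is regarded as a section of a power of $\ms L$. The $\omega_i$ define an injection
\[\ms N_P\hookrightarrow\bigoplus_{i=1}^g\ms L^{-\lambda_i}(mE).\]
By Lemmas~\ref{lem:codim} and~\ref{lem:gcd}, $m\deg E\le d/2$ for almost all $f$.
\end{proof}

\begin{prop}\label{prop:pencil}
For almost all $f$, every $K(s)$-point of the Picard scheme of $C_{f+s\bfe}$ is a multiple of $H$.
\end{prop}
\begin{proof}
Almost all $f$ have the following two properties.
\begin{itemize}
\item[(i)] $C_f$ is smooth, and $C_{f+s_0\bfe}$ is integral for every $s_0\in\bar K$.
\item[(ii)] $H$ is a single closed point, reduced and separable over $K$.
\end{itemize}
For (i), the lines in the direction $\bfe$ which meet $\A\setminus U$ lie in a hypersurface by Lemma~\ref{lem:codim}, so Lemma~\ref{lem:avoid}(a) applies. Property (ii) is trivial for $(\mathrm O_g)$. In the other families it holds as soon as the polynomial defining $H$ is irreducible of full degree modulo one place outside $S$. The limiting probability of this at a given place is bounded below, and the events at any finite set of places are independent for large $d$.

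Write the affine equation of $C_{f+s\bfe}$ as $\Phi(x,y)=s$, and consider this smooth curve over $\bar K(s)$. Its affine coordinate ring is obtained from $\bar K[x,y]$ by inverting the polynomials $\Phi-s_0$, which are irreducible by (i). This ring is therefore factorial, with unit group $\bar K(s)^\times$. It follows that the divisor class group of the projective curve is free abelian on the geometric points of $H$. By Tsen's theorem, this is the whole group of $\bar K(s)$-points of the Picard scheme. By (ii), its elements fixed by $\operatorname{Aut}(\bar K/K)$ are the multiples of $H$.
\end{proof}

\section{\bf A Linear Bound on the Heights of Exceptional Classes}\label{sect:height}

\begin{defn}\label{defn:generic}
Let $t\in K$ be a separating element. We call $f\in U_0(K)$ \emph{$N$-generic} if, for each $m\le N$, the $m^M$ power series
\[\tau(f_1)^{i_1}\cdots\tau(f_M)^{i_M},\qquad 0\le i_1,\dots,i_M<m,\]
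are linearly independent over $K$ modulo $\eps^{m^M}$.
\end{defn}

For each $m$, this is the nonvanishing of a determinant, which is a polynomial in the $\partial_jf_i$. The polynomial is nonzero in every characteristic, since substituting $\eps^{m^{i-1}}$ for $\tau(f_i)$ gives a permutation matrix. By Lemma~\ref{lem:avoid}(a), almost all $f$ are $N$-generic.

\begin{defn}
A class $P\in\Pic^k_{C_f}(K)$ with $0\le k\le g$ is \emph{exceptional} if either $k<g$ and $P\in W_k$, or $(\deg H)P-kH$ is torsion.
\end{defn}

\begin{thm}\label{thm:height}
There is an integer $N$, depending only on the family, with the following property. For every global function field $K$, every separating element $t$, every $N$-generic $f$, and every exceptional class $P$ on $C_f$,
\[h(P)\le N\bigl(h(f)+h(t)+g_B\bigr).\]
\end{thm}

The proof occupies the rest of this section.

\subsection{Heights of Derivatives}

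\begin{lemma}\label{lem:deriv}
Let $K'/K$ be a finite separable extension with different $\mathfrak D$, and let $x\in K'$. Then
\[h(\partial_jx)\le C_j\Bigl(h(x)+h(t)+g_B+\frac{\deg\mathfrak D}{[K':K]}\Bigr),\]
where $C_j$ depends only on $j$.
\end{lemma}
\begin{proof}
Fix a place of $K'$ with uniformizer $\pi$, and let $x_i,t_i$ be the Hasse derivatives of $x,t$ with respect to $\pi$. Then $\tau(x)=\sum_i x_i\delta^i$, where the power series $\delta$ solves $\sum_{i\ge1}t_i\delta^i=\eps$. The coefficient of $\eps^l$ in $\delta$ is a universal polynomial in $t_1^{-1},t_1,\dots,t_l$. The pole order of $x_i$ is at most $i+1$ times that of $x$, and similarly for $t_i$.

So the pole order of $\partial_jx$ is at most a constant times the sum of the pole orders of $x$ and $t$ and the order of the zero of $dt$. Now sum over the places. The divisor of zeros of $dt$ on $K'$ has degree at most $[K':K](2g_B+2h(t))+\deg\mathfrak D$.
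\end{proof}

\subsection{Passing to a Limit}
Suppose that Theorem~\ref{thm:height} is false. For each $i\ge1$, choose a counterexample $(K_i,t_i,f^{(i)},P_i)$ with $N=i$, and put $\eta_i=h(P_i)$. Fix a nonprincipal ultrafilter on the indices. Limits, and statements about the index $i$, are understood along it. We may assume that $k$ is constant, and that all the $P_i$ are exceptional for the same reason.

Let $L\subset\tilde L$ be the ultraproducts of the fields $K_i\subset K_i^{\rm sep}$. They may have characteristic $0$ or positive characteristic, and they inherit the operators $\partial_j$ and $\tau$. The $f^{(i)}$ and $P_i$ define $f\in U_0(L)$ and $P\in\Pic^k_{C_f}(L)$. For a point $x$ with coordinates in $\tilde L$, put
\[h^*(x):=\lim h(x_i)/\eta_i\in[0,\infty],\qquad F:=\{x\in L:h^*(x)=0\}.\]
Then $F$ is a subfield containing the coordinates of $f$. It is algebraically closed in $L$, because the height of a root of a monic polynomial is at most the sum of the heights of the coefficients. It is stable under every $\partial_j$ by Lemma~\ref{lem:deriv}. Definition~\ref{defn:generic} shows that
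\begin{equation}\label{eq:indep}
\tau(f_1),\dots,\tau(f_M)\in F[[\eps]]\text{ are algebraically independent over }F.
\end{equation}
In particular $f_1,\dots,f_M$ are algebraically independent over the prime field. By Proposition~\ref{prop:generic}, the Jacobian $A/F$ of $C_f$ is geometrically simple, and it is ordinary if $F$ has positive characteristic.

Embed $A$ in a projective space by a symmetric very ample line bundle. Any finite amount of data over $F$ is the ultraproduct of corresponding data over the $K_i$, with coefficients of height $o(\eta_i)$. The error terms in the usual proofs of functoriality of heights are bounded in terms of finitely many such coefficients. So for each fixed $m$ we have
\begin{equation}\label{eq:quadratic}
h(mx)=m^2h(x)+o(\eta_i),
\end{equation}
uniformly over all algebraic points $x$ of the $i$th Jacobian.

Put $Q=(\deg H)P-kH\in A(L)$. Then $h^*(Q)<\infty$. Since $h^*(P)=1$, the point $P$ is not algebraic over $F$. The morphism $P\mapsto Q$ is finite, so $Q$ is not algebraic over $F$ either.

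Applying \eqref{eq:quadratic} with $m=2$ to a point of maximal height in a finite subgroup shows that torsion points have height $o(\eta_i)$. Hence the $Q_i$ are not torsion. Therefore $k<g$ and $P\in W_k$. We conclude that
\begin{equation}\label{eq:Q}
Q\text{ is not algebraic over }F\text{, and lies on a proper closed $F$-subvariety of }A.
\end{equation}
We will show that this is impossible.

\subsection{Manin Maps}
Let $F_j=F[\eps]/(\eps^{j+1})$. For a quasi-projective $F$-scheme $X$, let $X^\tau_j$ be its base change along $\tau\colon F\to F_j$, and let $J_jX$ be the Weil restriction of $X_j^\tau$ to $F$. Applying $\tau$ to coordinates gives a map $\nabla_j\colon X(\tilde L)\to J_jX(\tilde L)$, which preserves $L$-points. The functor $J_j$ preserves fiber products, closed immersions, and affine schemes. On affine space, $\nabla_j$ lists the derivatives of order at most $j$ of the coordinates.

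The commutative group $J_jA$ is an extension of $A$ by a successive extension of $j$ vector groups. Let
\[\rho_j\colon J_jA\to \mathsf U_j:=\Spec\ms O(J_jA)\]
be its maximal affine quotient, and let $G_j$ be the kernel. The group $G_j$ is smooth and connected, and it has no nonconstant regular functions \cite[III, \S3.8]{DG}. The truncation maps $G_{j+1}\to G_j$ are surjective, because the quotient of $J_jA$ by the image of $G_{j+1}$ is affine. In particular $G_j$ surjects onto $G_0=A$, so $\mathsf U_j$ is a quotient of $\ker(J_jA\to A)$. Thus $\mathsf U_j$ is a vector group in characteristic $0$, and is killed by $p^j$ in characteristic $p$.

\begin{lemma}\label{lem:etale}
There is an $a\ge0$ such that $G_{a+j}\to G_a$ is an \'etale isogeny for every $j\ge0$.
\end{lemma}
\begin{proof}
In characteristic $0$, an extension of $A$ by a vector group with only constant regular functions is a quotient of the universal vector extension \cite{Bri}. So $\dim G_j\le2g$, and we choose $a$ to maximize $\dim G_a$.

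In characteristic $p$, we take $a=0$. If $p^e>j$, then $\tau$ is the identity on $p^e$th powers modulo $\eps^{j+1}$. Hence $(A^{(p^e)})^\tau_j=A^{(p^e)}\otimes_FF_j$, which gives a homomorphic section $A^{(p^e)}\to J_jA^{(p^e)}$. Composing with $J_j$ of the iterated Verschiebung gives a homomorphism $A^{(p^e)}\to J_jA$ lifting the Verschiebung. Its image is an abelian variety with affine quotient, so the image is $G_j$. Since $A$ is ordinary, the composite $A^{(p^e)}\to G_j\to A$ is an \'etale isogeny. Therefore so is $G_j\to A$.
\end{proof}

\begin{lemma}\label{lem:manin}
For every $j$, the point $\rho_j(\nabla_jQ)$ is $F$-rational.
\end{lemma}
\begin{proof}
Embed $\mathsf U_j$ in an affine space, linearly if the characteristic is $0$. Let $m$ be a positive integer, with $m\equiv1\pmod{p^{j+1}}$ if the characteristic is $p$. Choose $R\in A(\tilde L)$ with $mR=Q$. Then $\rho_j(\nabla_jQ)=m\rho_j(\nabla_jR)$, and by our choices multiplication by $m$ preserves $h^*$ on $\mathsf U_j$.

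Let $K_i'$ be generated over $K_i$ by the $m$-torsion and by $R_i$. We claim that its different has degree $o(\eta_i)$. The field $F(A[m])$ is generated by a root of a separable polynomial over $F$, and the discriminant of that polynomial gives the required bound for the $m$-torsion field. The further extension generated by $R_i$ is Galois of degree dividing $m^{2g}$, hence tame. It is unramified at the places of good reduction. The remaining places have total degree $O(h(f^{(i)}))=o(\eta_i)$, which proves the claim.

Over each standard affine chart of $A$, the map $\rho_j\nabla_j$ is given by fixed polynomials over $F$ in the derivatives of the coordinates. Lemma~\ref{lem:deriv} and \eqref{eq:quadratic} therefore give
\[h^*(\rho_j(\nabla_jQ))=h^*(\rho_j(\nabla_jR))\le C\,h^*(R)=C\,h^*(Q)/m^2,\]
with $C$ independent of $m$. Now let $m\to\infty$.
\end{proof}

\subsection{Higher Gauss Maps}
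Put $G=G_a$ and $z=\nabla_aQ$. Let $Z\subset J_aA$ be the closure of $z$ over $F$, with its reduced structure. It is geometrically irreducible, because $F$ is algebraically closed in $L$. By Lemma~\ref{lem:manin} it lies in a fiber of $\rho_a$. Hence $Z_L-z$ is a closed subscheme of $G_L$ passing through $0$.

Let $\ms O_l=\ms O_{G,0}/\mathfrak m^{l+1}$, and let $I_l\subset\ms O_l\otimes_FL$ be the ideal of $Z_L-z$. Let $F'\subset F(z)$ be the field generated over $F$ by the fields of definition of all the linear subspaces $I_l$.

\begin{lemma}\label{lem:gauss1}
For some integer $m\ge1$, the point $mQ$ is defined over a purely inseparable extension of $F'$.
\end{lemma}
\begin{proof}
Let $\sigma\in\operatorname{Aut}(\bar L/F')$. The irreducible schemes $Z_{\bar L}-z$ and $Z_{\bar L}-\sigma z$ have the same completion at $0$, so they have the same support. Thus translation by $\sigma Q-Q$ preserves the closure of the image of $Z_{\bar L}$ in $A_{\bar L}$. By \eqref{eq:Q} this is a proper closed subset. Since $A$ is geometrically simple, its stabilizer is finite, of order $m$ say. Then every $\sigma$ fixes $mQ$.
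\end{proof}

\begin{lemma}\label{lem:gauss2}
Inside $L((\eps))$, we have $\tau(F')\subset F((\eps))(z)$.
\end{lemma}
\begin{proof}
Fix $j$. By iterativity, the substitution $\eps\mapsto\eps_1+\eps_2$ defines a homomorphism $\psi\colon J_{a+j}A\to J_jJ_aA$. It lifts the truncation $\pi\colon J_{a+j}A\to J_aA$, and it sends $z':=\nabla_{a+j}Q$ to $\nabla_jz$. It maps $G_{a+j}$ into $J_jG$, because $J_jG$ is the kernel of a homomorphism to the affine group $J_j\mathsf U_a$.

By Lemma~\ref{lem:etale}, $\pi$ identifies the formal groups of $G_{a+j}$ and $G$. So $\psi\pi^{-1}$ is a homomorphism $\hat G\to J_jG$, or equivalently a homomorphism $\hat G\otimes_FF_j\to G^\tau_j$, and it is the identity modulo $\eps$. These maps are compatible as $j$ varies. On functions they induce isomorphisms
\[\Psi_l\colon\ms O_l\otimes_{F,\tau}F[[\eps]]\xrightarrow{\ \sim\ }\ms O_l\otimes_FF[[\eps]].\]

Let $Z'$ be the closure of $z'$ over $F$. By Lemma~\ref{lem:manin}, $z'$ and $z$ lie in fibers of $\rho_{a+j}$ and $\rho_a$ which are defined over $F$. These fibers are torsors under $G_{a+j}$ and $G$, so $\pi$ is \'etale between them. Hence $Z'\to Z$ is \'etale at the generic point, and $\pi$ identifies the completions at $0$ of $Z'_L-z'$ and $Z_L-z$. Moreover $\psi(Z')\subset J_jZ$, since $\psi(z')=\nabla_jz$. Therefore
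\[\psi(Z'_L-z')\subset(J_jZ)_L-\nabla_jz=J_j(Z_L-z),\]
where the last jet space is formed over $L$.

Choose an $F$-basis of $\ms O_l$. The above inclusions, for all $j$, say that $\Psi_l\,\tau(I_l)\subset I_l\otimes_LL[[\eps]]$. So the points $\tau(I_l)$ and $\Psi_l^{-1}I_l$ of the Grassmannian over $L((\eps))$ are equal. The matrix $\Psi_l$ has entries in $F[[\eps]]$, and $I_l$ is defined over $F(z)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
By Lemma~\ref{lem:gauss1}, there is an isogeny $A\to A'$ over $F$ carrying $Q$ to a point $Q'\in A'(F')$: multiply by $m$, and in positive characteristic follow this by a power of Frobenius. By \eqref{eq:Q}, some affine coordinate $y$ of $Q'$ is transcendental over $F$. Then $\tau(y)$ is transcendental over $F((\eps))$, as one sees by reducing a primitive relation modulo $\eps$.

Let $A'^\tau$ be the base change of $A'$ along $\tau\colon F\to F((\eps))$. The fields $L$ and $F((\eps))$ are linearly disjoint over $F$, so $F((\eps))(z)$ is the function field of $Z\otimes_FF((\eps))$. By Lemma~\ref{lem:gauss2}, the point $\tau(Q')$ defines a nonconstant rational map
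\[Z\otimes_FF((\eps))\dashrightarrow A'^\tau.\]

Extend scalars to an algebraic closure $\Omega$ of $F((\eps))$. Choose two $\bar F$-points of $Z$ with distinct images, and an irreducible curve over $\bar F$ joining them. The Jacobian of its smooth projective model has a nonzero homomorphism over $\Omega$ to the simple abelian variety $A'^\tau_\Omega$. By Chow's theorem \cite{Con}, the abelian subvarieties over $\Omega$ of this Jacobian are defined over $\bar F$. So $A'^\tau_\Omega$ is isogenous to an abelian variety defined over $\bar F$.

But $A'^\tau$ is isogenous to the Jacobian of $C_{\tau(f)}$. By \eqref{eq:indep}, this curve is the generic member of the family over $\bar F$. This contradicts Proposition~\ref{prop:generic}.
\end{proof}

\section{\bf An Upper Bound on the Number of Curves with a Small Class}\label{sect:count}

\subsection{Thickening a Section}
For a line bundle $\ms M$ on $B$, let $T(\ms M)$ be its total space, and let $B_j(\ms M)$ be the $j$th infinitesimal neighborhood of the zero section. The structure sheaf of $B_j(\ms M)$ is $\bigoplus_{i=0}^j\ms M^{-i}$. An effective divisor $D$ gives a morphism $T(\ms M(-D))\to T(\ms M)$.

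Let $X\to T=T(\ms M)$ be a projective morphism, and let $P\colon B\to X$ lift the zero section. Write $\ms N$ for the dual of $P^*\Omega_{X/T}$, and $\Sec(X)$ for the scheme of sections of $X\to B$. No smoothness is assumed.

\begin{prop}\label{prop:thicken}
Let $\nu\ge1$ and $\delta\ge0$ be integers, and put $\beta=\nu^2(\delta+2g_B+2)$. Suppose that $\deg\ms M>2\beta$, that all nonzero subsheaves of $\ms N$ have slope less than $-2\beta$, and that
\begin{equation}\label{eq:dimsec}
\dim_P\Sec(X)\ge\deg\ms M-\delta.
\end{equation}
Then there is an effective divisor $D$ of degree at most $\beta$ such that $P$ extends to a $T$-morphism $B_\nu(\ms M(-D))\to X$.
\end{prop}
\begin{proof}
We extend one order at a time, adding to $D$ a divisor of degree at most $\beta/\nu$ at each step. Let $1\le j\le\nu$, and suppose that $P$ has been extended to $B_{j-1}(\ms M(-D))$. Replace $\ms M$ by $\ms M(-D)$, and $X$ by its pullback. This does not change $\ms N$. It cuts $\Sec(X)$ by at most $\deg D$ equations, so \eqref{eq:dimsec} still holds. We now have $\mu:=\deg\ms M>\beta>\delta$, and an extension $\sigma\colon B_{j-1}(\ms M)\to X$.

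\smallskip\noindent\emph{Step 1: the obstruction.}
Let $\mathbb L$ be the derived pullback along $P$ of the cotangent complex of $X/T$. The obstruction to extending $\sigma$ to $B_j(\ms M)$ is a class $o\in\Ext^1(\mathbb L,\ms M^{-j})$, which is functorial in the square-zero extension \cite[III.2.2]{Ill1}.

The complex $R\ms Hom(\mathbb L,\ms O_B)$ has no cohomology in negative degrees. It has $\ms N$ in degree $0$, and some coherent sheaf $\ms T$ in degree $1$. Since $B$ is a smooth curve, its truncation to degrees at most $1$ splits. So, functorially in the line bundle $\ms F$,
\[\Ext^1(\mathbb L,\ms F)=H^1(B,\ms N\otimes\ms F)\oplus H^0(B,\ms T\otimes\ms F).\]
Thus $o$ consists of an extension $0\to\ms N\to\ms W_0\to\ms M^j\to0$ and a map $\ms M^j\to\ms T$. Let $\ms W\subset\ms W_0$ be the preimage of the kernel of this map. For a map of line bundles $\ms F\to\ms M^j$, the image of $o$ in $\Ext^1(\mathbb L,\ms F^{-1})$ vanishes if and only if the map lifts to $\ms W$.

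\smallskip\noindent\emph{Step 2: the tangent cone.}
Let $(R,\mathfrak m)$ be the local ring of $\Sec(X)$ at $P$. Since $H^0(B,\ms N)=0$, the map $\Sec(X)\to H^0(B,\ms M)$ is injective on the tangent space at $P$. So the tangent cone $\Gamma=\Spec\bigoplus_i\mathfrak m^i/\mathfrak m^{i+1}$ is a closed cone in $H^0(B,\ms M)$, of dimension at least $\mu-\delta$. We claim that for every $s\in\Gamma(\bar\F_q)$, the section $s^j$ of $\ms M^j$ lifts to $\ms W$.

Put $R_i=R/\mathfrak m^{i+1}$. The universal section over $R_i$ lies over a morphism $\phi_i\colon B\times\Spec R_i\to B_i(\ms M)$. Over $R_{j-1}$, it agrees with $\sigma\phi_{j-1}$. Indeed, both lift $\phi_{j-1}$ and extend $P$, and such a lift is unique because $H^0(B,\ms N)=0$. Hence $\sigma\phi_{j-1}$ extends to a lift of $\phi_j$. By functoriality, $o$ is killed by the map
\[\phi_j^*\colon\ms M^{-j}\to\ms O_B\otimes\mathfrak m^j/\mathfrak m^{j+1}.\]
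The composite of this map with evaluation at $s$ is multiplication by $s^j$. This proves the claim.

\smallskip\noindent\emph{Step 3: counting sections.}
Fix a geometric point $b$ of $B$. Requiring one more order of vanishing at $b$ lowers the dimension of a cone by at most one. So the nonzero elements of $\Gamma(\bar\F_q)$ have at least $\mu-\delta$ distinct orders of vanishing at $b$.

Let $\ms A$ be a line bundle of degree $\alpha=2g_B+j$. Over $\bar\F_q$, it has sections vanishing at $b$ to each of the orders $0,\dots,j-1$. Multiplying these by the sections $s^j$ gives at least $j(\mu-\delta)$ sections with distinct orders of vanishing. By Step 2,
\[h^0(B,\ms W\otimes\ms A)\ge j(\mu-\delta).\]

Let $\ms G\subset\ms W\otimes\ms A$ be the subsheaf generated by the global sections. Its image in $\ms M^j\otimes\ms A$ is nonzero, so the image is $\ms M^j\otimes\ms A(-D')$ for an effective divisor $D'$. Let $r_0$ be the rank of the kernel, which is a subsheaf of $\ms N\otimes\ms A$. A globally generated bundle satisfies $h^0\le\deg+\rank$, so
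\[j(\mu-\delta)\le r_0(\alpha+1-2\beta)+(j\mu+\alpha-\deg D'+1),\]
with strict inequality if $r_0>0$. Rearranging gives
\[\deg D'+r_0(2\beta-\alpha-1)\le j\delta+\alpha+1\le\beta/\nu.\]
Since $\alpha+1\le\beta$, this forces $r_0=0$ and $\deg D'\le\beta/\nu$.

So $\ms M^j(-D')$ lifts to $\ms W$, and therefore so does its subsheaf $\ms M(-D')^j$. By Step 1, the pullback of $\sigma$ extends to $B_j(\ms M(-D'))$.
\end{proof}

\subsection{From Thickenings to Pencils}
Fix $\kappa>0$. With $r,u,c$ as in Construction~\ref{con:Y}, choose an integer $m>4(\kappa+u)$, and put
\[\nu=m+c(rm+1),\qquad\delta=\lfloor d/(8\nu^2)\rfloor,\qquad\ms M=\ms L^{w_1}.\]
For $f\in V(\ms L)$, let $X_f\to T(\ms M)$ be the pullback of $Y_{\ms L}$ along the pencil $s\mapsto f+s\bfe$.

\begin{prop}\label{prop:codim}
Let $d$ be large, and let $f$ satisfy the conclusions of Propositions~\ref{prop:negative} and~\ref{prop:pencil}. Let $P\in\ms P_f(K)$ have $h(P)\le\kappa d$. If $P$ is not a multiple of $H$, then
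\[\dim_P\Sec(X_f)<\deg\ms M-\delta.\]
\end{prop}
\begin{proof}
Suppose that the inequality fails. For large $d$ we have $\nu^2(\delta+2g_B+2)<d/4$, so Proposition~\ref{prop:thicken} applies. It extends $P$ to $B_\nu(\ms M')$, for a line bundle $\ms M'\subset\ms M$ of degree $\mu'\ge d/2$. The extension is given by a line bundle $\tilde{\ms H}$ on $B_\nu(\ms M')$ restricting to $\ms H$, and sections $\tilde x_i$ of $\tilde{\ms H}\otimes\ms L^{u_i}$. After renumbering, $\tilde x_0$ is nonzero at the generic point of $B$.

Let $\ms R=\bigoplus_{j<m}\ms M'^{-j}$. For $1\le i\le r$, consider the map of vector bundles on $B$
\[(\ms R\otimes\ms L^{-u_0})\oplus(\ms R\otimes\ms L^{-u_i})\longrightarrow\tilde{\ms H},\qquad(\alpha,\gamma)\longmapsto\alpha\tilde x_0-\gamma\tilde x_i.\]
The source has rank $2m$ and degree at least $-m(m-1)\mu'-2mud$. The target is filtered by the line bundles $\ms H\otimes\ms M'^{-j}$ with $0\le j\le\nu$. So its subsheaves of rank $2m$ have degree at most $2m\deg\ms H-m(2m-1)\mu'$. If the map were injective, then \eqref{eq:degH} would give $m\mu'\le2(\kappa+u)d$, contrary to the choice of $m$.

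The generic fiber of $B_\nu(\ms M')$ is $\Spec K[s]/(s^{\nu+1})$. We have thus found $\alpha_i,\gamma_i\in K[s]$ of degree less than $m$, not both zero, with
\[\alpha_i\equiv\gamma_i\,\tilde x_i/\tilde x_0\pmod{s^{\nu+1}}.\]
Then $\gamma_i\ne0$. The function $\xi_i=\alpha_i/\gamma_i$ is regular at $s=0$, and it agrees with $\tilde x_i/\tilde x_0$ modulo $s^{\nu+2-m}$. Put $\xi=(1,\xi_1,\dots,\xi_r)$.

If $\Theta$ is one of the equations of $Y$, then $(\gamma_1\cdots\gamma_r)^c\,\Theta(\xi,f+s\bfe)$ is a polynomial of degree at most $c(rm+1)$. It is divisible by $s^{\nu+2-m}$, so it is zero. Hence $\xi$ is a $K(s)$-point of the Picard scheme of $C_{f+s\bfe}$, and it specializes to $P$ at $s=0$. By Proposition~\ref{prop:pencil} it is a multiple of $H$. Therefore so is $P$, a contradiction.
\end{proof}

\subsection{Counting Curves with a Small Class}
We use B\'ezout's inequality in the following form \cite[Proposition 2.3]{HS}. Intersect an irreducible affine variety of dimension $e$ and degree $D$, over an algebraically closed field, with any number of hypersurfaces of degree at most $c$. Then the degrees of the irreducible components of the intersection sum to at most $Dc^e$. Taking the hypersurfaces $x_i^q=x_i$ shows that such a variety over $\bar\F_q$ has at most $Dq^e$ points with coordinates in $\F_q$.

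\begin{thm}[= Theorem~\ref{thma:small}]\label{thm:small}
Put $C_1=w_1+1+(r+1)(\kappa+u+1)$, and suppose that $q>c^{8\nu^2C_1}$. Then for almost all $f$, every $P\in\ms P_f(K)$ with $h(P)\le\kappa d$ is a multiple of $H$.
\end{thm}
\begin{proof}
It suffices to bound the number of $f$ which satisfy the conclusions of Propositions~\ref{prop:negative} and~\ref{prop:pencil} and carry a class $P$ violating the theorem. Fix $f_2,\dots,f_M$ and the line bundle $\ms H$ attached to $P$. By \eqref{eq:degH}, there are $O(d)$ choices for $\ms H$.

The tuples $(f_1,x_0,\dots,x_r)$ lie in the affine space
\[H^0(B,\ms M)\oplus\bigoplus_{i=0}^rH^0(B,\ms H\otimes\ms L^{u_i}),\]
which has dimension at most $C_1d$. The equations of $Y$ cut out a closed subscheme $\Xi$ of this space by polynomials of degree at most $c$. So the geometric irreducible components of $\Xi$ have total degree at most $c^{C_1d}$.

Consider the open subset of $\Xi$ where the $x_i$ have no common zero. For each of our $f$, it maps to $\Sec(X_f)$, and the fibers are the orbits under scaling of the $x_i$. By Proposition~\ref{prop:codim}, each pair $(f,P)$ under consideration gives an $\F_q$-point of $\Xi$ lying on a component of dimension at most $\deg\ms M-\delta$. There are at most $c^{C_1d}q^{\deg\ms M-\delta}$ such points.

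The number of choices for $f_1$ is $q^{\deg\ms M+1-g_B}$. So the proportion of the $f$ in question is
\[O\bigl(d\,c^{C_1d}q^{-d/(8\nu^2)}\bigr),\]
with an implied constant depending on $K$ and $\kappa$. This tends to $0$ as $d\to\infty$.
\end{proof}

\section{\bf Proof of the Main Result}\label{sect:main}

\begin{thm}\label{thm:main}
There is a constant $q_0$, depending only on the family, such that for $q\ge q_0$ and almost all $f$, every exceptional class on $C_f$ is a multiple of $H$. In particular, Theorem~\ref{thma:main} holds.
\end{thm}
\begin{proof}
Take $N$ from Theorem~\ref{thm:height}, and put $\kappa=N(1+\max_iw_i)$. Almost all $f$ are $N$-generic. Once $d\ge h(t)+g_B$, every exceptional class on such a curve has height at most $\kappa d$. Now apply Theorem~\ref{thm:small}. Its lower bound on $q$ depends only on the family, because $\kappa$ does.

An effective divisor of degree less than $g$ has exceptional class. By Hilbert's Theorem 90, two divisors over $K$ giving the same point of the Picard scheme are linearly equivalent over $K$. This gives Theorem~\ref{thma:main}.
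\end{proof}

\begin{proof}[Proof of Corollary~\ref{cora:explicit}]
On a smooth plane curve, the linear system $|jH|$ is cut out by the forms of degree $j$. So closed points of degree less than $g$ are complete intersections, and their degrees are divisible by $n$. If $n\ge5$, then $n<g$, so there is no closed point of degree less than $n$. Any line section is then a closed point of degree $n$.

In the family $(\mathrm E_g)$, the sections of $jH$ with $j\le g$ are the polynomials in $x$ of degree at most $j$. In the family $(\mathrm O_g)$, the sections of $jP_\infty$ with $j\le2g$ are the polynomials in $x$ of degree at most $j/2$. This gives (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cora:isolated}]
Let $f$ be as in Theorem~\ref{thm:main}, and let $x$ be an isolated point of degree $k$ on $C_f$. Riemann--Roch gives $k\le g$. If $k<g$, then $[x]$ is exceptional. If $k=g$, then $W_g=\Pic^g$, so the Jacobian must have rank $0$. Then $(\deg H)[x]-gH$ is torsion, and again $[x]$ is exceptional.

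In both cases $x$ is linearly equivalent to $jH$ for some $j\ge1$. But $h^0(jH)\ge2$, unless the family is $(\mathrm O_g)$ and $j=1$. In that case $x=P_\infty$.
\end{proof}

\appendix
\section{\bf Sieve Estimates}\label{app:sieve}

We keep the trivializations of Section~\ref{sect:conv}. By Riemann--Roch, $f\in V(\ms L)$ is uniformly distributed modulo any fixed effective divisor once $d$ is large.

\begin{lemma}\label{lem:avoid}
\leavevmode
\begin{itemize}
\item[(a)] A nonzero polynomial over $K$ in finitely many of the $\partial_jf_i$ takes a nonzero value for almost all $f$.
\item[(b)] Let $\Delta$ be a nonzero weighted homogeneous polynomial over $\F_p$, let $v$ be a place, and let $\eta>0$. For almost all $f$, the section $\Delta(f)$ vanishes to order at most $\eta d$ at $v$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Choose $v\notin S$ at which the polynomial has nonzero reduction. Since $t$ is \'etale at $v$, the map $\tau$ identifies $\ms O_v/\mathfrak m_v^l$ with $\F_v[\eps]/(\eps^l)$. So for large $d$, the relevant $\partial_jf_i$ are independent and uniform modulo $v$. The polynomial therefore vanishes with probability at most its degree divided by $\#\F_v$. Now let $\deg v\to\infty$.

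(b) The zero set of $\Delta$ in $\ms O_v^M$ has Haar measure zero, so the measure of $\{v(\Delta)\ge l\}$ tends to $0$ as $l\to\infty$.
\end{proof}

The proof of the next lemma translates $f$ by $p$th power multiples of a fixed element, a variant of a device of Poonen \cite{Poo}.

\begin{lemma}\label{lem:gcd}
Let $\Delta$ be a nonconstant, squarefree, weighted homogeneous polynomial over $\F_p$. Let $\Sigma\subset(\A\times\A)_{\F_p}$ be closed of codimension at least $2$. Call $v$ bad for $f$ if $v\in S$ or if $(f,\partial_1f)$ reduces into $\Sigma$ modulo $v$. Then for each $\eta>0$ and almost all $f$,
\[\sum_{v\text{ bad}}v(\Delta(f))\deg v\le2\eta d.\]
\end{lemma}
\begin{proof}
Write $\hat f=(f,\partial_1f)$, and put $\Delta'(a,a')=\sum_ia_i'\,\partial\Delta/\partial a_i$. Since $\Delta$ is squarefree over a perfect field, the ideal $(\Delta,\Delta')$ has height $2$. Its product with the ideal of $\Sigma$ therefore contains two coprime nonconstant polynomials $\Theta_1,\Theta_2$.

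If $v\notin S$, then $v(\Delta'(\hat f))=v(\partial_1(\Delta(f)))\ge v(\Delta(f))-1$. So at a bad place $v\notin S$,
\begin{equation}\label{eq:gcd}
v(\Delta(f))\le\min\bigl(v(\Theta_1(\hat f)),v(\Theta_2(\hat f))\bigr).
\end{equation}

By Lemma~\ref{lem:avoid}(a), we can fix $e\in K^M$, with no poles outside $v_0$, such that the top degree forms of $\Theta_1$ and $\Theta_2$ are nonzero at $\hat e$. The polynomials $\Theta_i(\xi+\lambda\hat e)$ in $\lambda$ then have leading coefficients in $K^\times$. They are coprime, so their resultant $\mathrm{Res}(\xi)$ is a nonzero polynomial in $\xi$. For almost all $f$ we have $\mathrm{Res}(\hat f)\ne0$. Moreover $h(\mathrm{Res}(\hat f))\le Cd$ for a constant $C$.

Fix $l\ge1$, and let $W$ be the additive group of $p$th powers of polynomials in $t$ of degree less than $l$. For large $d$, the group $We$ is a subgroup of $V(\ms L)$ of order $q^l$. For $w\in W$ we have $\widehat{f+we}=\hat f+w\hat e$. Choose a finite set of places $S'\supset S$ such that the two leading coefficients and all nonzero elements of $W$ are $S'$-units.

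If $\mathrm{Res}(\hat f)\ne0$, then the ring
\[\ms O_{S'}[\lambda]\big/\bigl(\Theta_1(\hat f+\lambda\hat e),\Theta_2(\hat f+\lambda\hat e)\bigr)\]
has $\F_q$-dimension $\sum_{v\notin S'}v(\mathrm{Res}(\hat f))\deg v\le Cd$. By the Chinese remainder theorem, it surjects onto the product of its specializations at the points $\lambda=w\in W$. So at most $C/\eta$ of these specializations have dimension greater than $\eta d$.

By \eqref{eq:gcd}, the bad places outside $S'$ therefore contribute more than $\eta d$ for at most $C/\eta$ elements of the coset $f+We$. By Lemma~\ref{lem:avoid}(b), the places in $S'$ contribute at most $\eta d$ for almost all $f$. Hence the exceptions have upper density at most $C/(\eta q^l)$. The constant $C$ does not depend on $l$, so we may let $l\to\infty$.
\end{proof}

\end{document}
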